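\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GK}{GKdim}

\title{Amitsur's problem for finitely presented algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Jacobson radical of a finitely presented algebra need not be nil. We prove that a field $K$ admits such an algebra exactly when it has finite transcendence degree over its prime field, and that the algebra can then be chosen prime and of Gelfand--Kirillov dimension three. The examples come from a realization theorem: over a finitely generated field, the corners $eRe$ of finitely presented algebras $R$ are precisely the recursively presented algebras. The algebra $R$ is built on a graph with three vertices and coloured connecting edges, each colour having its own commutation rule.
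\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

For an associative algebra $R$ over a field $K$, let $J(R)$ denote its Jacobson radical. Every nil ideal is contained in $J(R)$, and Hilbert's Nullstellensatz shows that $J(R)$ is itself nil when $R$ is commutative and finitely generated. This remains true for finitely generated PI-algebras, whose radical is even nilpotent by the Razmyslov--Kemer--Braun theorem \cite{Braun}. By a theorem of Amitsur \cite{Am56}, $J(R)$ is nil for every finitely generated algebra over an uncountable field.

Amitsur asked whether the hypothesis on the field can be dropped, and Beidar \cite{Beidar} found finitely generated counterexamples over countable fields. Bell \cite{Bell} refined constructions of Beidar and Small to obtain prime counterexamples of Gelfand--Kirillov dimension three. Smoktunowicz and Bartholdi \cite{SB} constructed radical ones of dimension two, and a general framework for examples of Beidar's type was given in \cite{AAJZ}. All these constructions impose infinitely many relations, in order to supply quasi-inverses one at a time. They leave untouched the finitely presented form of Amitsur's problem (see the survey \cite{Smok} for this circle of questions):

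\smallskip
\begin{center}
\emph{Is the Jacobson radical of a finitely presented algebra always nil?}
\end{center}
\smallskip

\noindent To our knowledge, no counterexample was known over any field. The closest recent result is the construction in \cite{OAI} of a finitely presented radical algebra over $\mathbb F_2$ which is not nilpotent. That algebra is nil, so it does not decide the question.

We answer the question over every field. Our starting point is the following realization theorem. Recall that a \emph{corner} of $R$ is an algebra $eRe$, where $e\in R$ is an idempotent.

\begin{thmx}\label{ThmA}
Let $K$ be a finitely generated field. A $K$-algebra $C$ is isomorphic to a corner of a finitely presented $K$-algebra $R$ if and only if $C$ is recursively presented. If in addition $C$ is nonzero and finitely generated, one can choose $R$ with $\GK R=\GK C+2$.
\end{thmx}

Belyaev \cite{Belyaev} proved the analogue for algebras of Higman's theorem \cite{Higman}: over such a field, every recursively presented algebra embeds in a finitely presented one. An embedding gives no control of the radical, whereas $J(eRe)\subseteq J(R)$ for every corner. Thus Theorem \ref{ThmA}, applied to the local domain $C=K[x]_{(x)}$, already yields a finitely presented algebra whose radical contains the non-nilpotent element $x$. A closer study of the construction gives the complete answer.

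\begin{thmx}\label{ThmB}
For a field $K$, the following conditions are equivalent:
\begin{enumerate}[\rm(i)]
\item $K$ has finite transcendence degree over its prime field.
\item Some finitely presented $K$-algebra has a Jacobson radical which is not nil.
\item There is a finitely presented prime $K$-algebra of Gelfand--Kirillov dimension three with a corner isomorphic to $K[x]_{(x)}$.
\end{enumerate}
\end{thmx}

In particular, the answer is negative over $\mathbb Q$, over finite fields and over their algebraic closures. The dividing line differs from the one for finitely generated algebras, where counterexamples exist over all countable fields. We do not know whether the dimension of a finitely presented counterexample can be less than three. Over finite fields there is a short explicit counterexample, given in Example \ref{ex:explicit}, whose verification needs no computability theory.

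\subsection*{\sc Outline of the method}\hfill\\

The design of our algebras has a parallel in the work of Ara, Bosa and Pardo \cite{ABP}, who realize finitely generated conical refinement monoids by regular rings attached to adaptable separated graphs. Their guiding idea is to colour the edges leaving a vertex, so that a single vertex can obey several independent relations, one for each colour. The connecting edges carry commutation rules which turn a variable at the source into a different variable at the range, and the corners of the resulting algebra are identified through a representation of Toeplitz type \cite[Section 2]{ABP}. Our construction prescribes a corner instead of a monoid. We need none of the theorems of \cite{ABP}, and our graph, drawn below, is not adaptable in their sense.

\begin{center}
\begin{tikzpicture}[->,thick,vtx/.style={circle,draw,font=\small}]
\node[vtx] (0) at (2,-2) {$v_0$};
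\node[vtx] (1) at (0,0) {$v_1$};
\node[vtx] (2) at (4,0) {$v_2$};
\path (0) edge node[below left] {$\lambda$} (1)
(2) edge node[below right] {$\rho$} (0)
(1) edge[out=150,in=210,looseness=7] node[left] {$\alpha$} (1)
(2) edge[out=30,in=-30,looseness=7] node[right] {$\beta$} (2)
(1) edge[bend left=20,color=blue] node[above] {$h_\kappa$} (2)
(1) edge[bend right=12,dashed,color=red] node[below] {$h_{\kappa'}$} (2);
\end{tikzpicture}
\end{center}

After the preliminaries of Section \ref{sect:prelim}, the proof has four steps.

\medskip
(1) In Section \ref{sect:algebras} we attach a finitely presented algebra $R(\cS)$ to each finite system $\cS$ of recurrences such as $F(pm+q)=G(p'm+q')$. The terms of the sequences are closed paths at $v_0$, and a connector with the rule $h_\kappa\beta=\alpha^ph_\kappa$ multiplies indices by $p$. The corner at $v_0$ is exactly the algebra presented by all instances of the recurrences.

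\medskip
(2) In Section \ref{sect:machines} we use such systems to impose recursively enumerable sets of linear relations. Registers are stored as exponents of primes, as in Minsky \cite{Minsky} and Conway \cite{Conway}. Words of the shape $\lambda\alpha^mh\beta^n\rho$ are also familiar from the simulation of Minsky machines in semigroups, see \cite{KS}. The coding creates infinitely many unwanted copies of each unknown. These copies coincide when the algebra to be realized is a quotient or a localization of a finitely presented one.

\medskip
(3) In Section \ref{sect:corners} we reduce Theorem \ref{ThmA} to that case, by a form of the affinization of Beidar and Small.

\medskip
(4) In Section \ref{sect:radical} we show that finitely many further relations make the algebra prime, and we prove Theorem \ref{ThmB}.

\section{Preliminaries}\label{sect:prelim}

We write $\Z^+$ for the set of non-negative integers. Algebras and their homomorphisms are unital, and the unit of a corner $eRe$ is $e$.

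\subsection{Rings and algebras}
For every idempotent $e$ of a ring $R$ we have
\begin{equation}\label{eq:radical}
J(eRe)=eJ(R)e\subseteq J(R),
\end{equation}
see \cite[Theorem 21.10]{Lam}.

Let $A$ be a $K$-algebra. An \emph{$A$-ring} is a $K$-algebra $T$ with a $K$-algebra homomorphism $A\to T$. We call an $A$-ring $C$ \emph{epic} if $c\otimes1=1\otimes c$ in $C\otimes_AC$ for all $c\in C$. This is the usual criterion for $A\to C$ to be a ring epimorphism. It clearly holds if $A\to C$ is surjective, or if $A$ is commutative and $C$ is a localization of $A$.

\begin{lemma}\label{lem:epic}
Let $C$ be an epic $A$-ring and let $T$ be an $A$-ring. There is at most one $A$-bimodule map $\varphi\colon C\to T$ with $\varphi(1)=1$, and such a map is a homomorphism of $A$-rings.
\end{lemma}

\begin{proof}
If $\varphi$ and $\psi$ are two such maps, then $c\otimes c'\mapsto\varphi(c)\psi(c')$ is well defined on $C\otimes_AC$. Since $c\otimes c'=cc'\otimes1=1\otimes cc'$, we get $\varphi(c)\psi(c')=\varphi(cc')=\psi(cc')$. Both assertions follow.
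\end{proof}

\subsection{Growth}
Given a finite generating set of an algebra $R$, let $R_n$ be the span of the words of length at most $n$. The \emph{Gelfand--Kirillov dimension} of $R$ is
$$\GK R=\limsup_{n\to\infty}\frac{\log\dim_KR_n}{\log n}.$$
It does not depend on the generating set, it is unchanged by extension of the base field, and it does not increase on passing to a quotient; see \cite{KL}. For a subspace $V$ of an algebra, $V^n$ denotes the span of all products of $n$ elements of $V$.

\subsection{Recursive presentations and register machines}\label{subsect:machines}
Let $K$ be a finitely generated field. Then $K$ is computable, so we can speak of recursively enumerable subsets of the free algebra $K\langle x_0,x_1,\dots\rangle$. A $K$-algebra is \emph{recursively presented} if it is isomorphic to the quotient of this free algebra by the ideal generated by such a subset. That ideal is then recursively enumerable too. Recursively presented algebras need not be finitely generated.

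A \emph{register machine} has finitely many registers $y_1,\dots,y_s$ with values in $\Z^+$, and finitely many states, including an initial state $\sigma_0$ and a halting state $\sigma_\infty$. Each state $\sigma\ne\sigma_\infty$ has one instruction, of one of two kinds:
\begin{enumerate}[\rm(M1)]
\item add $1$ to $y_j$ and go to $\sigma'$;
\item if $y_j=0$ go to $\sigma'$, and otherwise subtract $1$ from $y_j$ and go to $\sigma''$.
\end{enumerate}
We use the following classical fact \cite[Chapter 11]{Minsky}. For every recursively enumerable set $S\subseteq(\Z^+)^3$ there is a register machine, with $s\ge3$, which halts when started in $\sigma_0$ with contents $(a_1,a_2,a_3,0,\dots,0)$ if and only if $(a_1,a_2,a_3)\in S$.

\section{The algebras}\label{sect:algebras}

In this section $K$ is any field, and $A$ is a $K$-algebra with a fixed finite presentation.

\subsection{Systems of recurrences and the algebra $R(\cS)$}

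\begin{definition}\label{def:system}
A \emph{system} $\cS$ over $A$ consists of finitely many symbols $F,G,\dots$, standing for sequences indexed by $m\in\Z^+$, and finitely many \emph{rules} of the following kinds:
\begin{enumerate}[\rm(R1)]
\item $F(pm+q)=G(p'm+q')$ for all $m$, with integers $p,p'\ge1$ and $q,q'\ge0$;
\item $G(m)=uF(m)$ for all $m$, with $u\in A$;
\item $G(m)=F(m)u$ for all $m$, with $u\in A$;
\item $H(m)=F(m)+G(m)$ for all $m$;
\item $F(0)=u$, with $u\in A$.
\end{enumerate}
We denote by $C(\cS)$ the $A$-ring with generators $F(m)$, for all symbols $F$ and all $m\in\Z^+$, and with all instances of the rules as relations. Thus the homomorphisms from $C(\cS)$ to an $A$-ring $T$ are the solutions of $\cS$ in $T$.

The \emph{colours} of $\cS$ are the triples $(F,1,0)$, for all symbols $F$, together with the triples $(F,p,q)$ and $(G,p',q')$ which occur in its rules of kind (R1).
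\end{definition}

\begin{definition}\label{def:algebra}
The $K$-algebra $R(\cS)$ is generated by $v_0,v_1,v_2,\lambda,\alpha,\beta,\rho$, by the generators of $A$, and by one \emph{connector} $h_\kappa$ for each colour $\kappa$. We write $h_F$ for $h_{(F,1,0)}$, and we put $\alpha^0=v_1$ and $\beta^0=v_2$. The relations come in three blocks.

\smallskip
\noindent\textbf{Block 1.} The $v_i$ are orthogonal idempotents with sum $1$, and
$$\lambda=v_0\lambda v_1,\quad \alpha=v_1\alpha v_1,\quad h_\kappa=v_1h_\kappa v_2,\quad \beta=v_2\beta v_2,\quad \rho=v_2\rho v_0.$$
The generators $u$ of $A$ satisfy $u=v_0uv_0$ and the defining relations of $A$, with $v_0$ in place of $1$.

\smallskip
\noindent\textbf{Block 2.} For each colour $\kappa=(F,p,q)$,
$$h_\kappa\beta=\alpha^ph_\kappa,\qquad h_\kappa\rho=\alpha^qh_F\rho .$$

\noindent\textbf{Block 3.} Each rule of $\cS$ contributes one relation, according to its kind:
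\begin{gather*}
\text{(R1)}\ \ \lambda h_{(F,p,q)}=\lambda h_{(G,p',q')},\qquad
\text{(R2)}\ \ \lambda h_G=u\lambda h_F,\\
\text{(R3)}\ \ h_G\rho=h_F\rho u,\qquad
\text{(R4)}\ \ h_H=h_F+h_G,\qquad
\text{(R5)}\ \ \lambda h_F\rho=u .
\end{gather*}
\end{definition}

The algebra $R(\cS)$ is finitely presented. We set $e=v_0$. By Block 1, $eR(\cS)e$ is an $A$-ring, and $R(\cS)$ is spanned by the paths of the graph in the Introduction, where the generators of $A$ are added as loops at $v_0$.

\subsection{A representation of $R(\cS)$}\label{subsect:rep}
Let $C$ be any $A$-ring. Consider the right $C$-module
$$P=P_0\oplus P_1\oplus P_2,\qquad P_0=C,\quad P_1=\prod_{m\in\Z^+}C,\quad P_2=\bigoplus_{n\in\Z^+}\delta_nC,$$
where $P_2$ is free on the $\delta_n$. Let $v_i$ act as the projection onto $P_i$, and let $A$ act on $P_0$ by left multiplication. For $\eta\in P_1$ and $c\in P_0$, put
\begin{equation}\label{eq:rep}
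\lambda\eta=\eta(0),\qquad(\alpha\eta)(m)=\eta(m+1),\qquad\beta\delta_n=\delta_{n+1},\qquad\rho c=\delta_0c .
\end{equation}
Each of these $C$-linear maps is extended by zero on the other two summands.

\begin{theorem}\label{thm:corner}
For every system $\cS$ there is an isomorphism of $A$-rings
$$\psi\colon C(\cS)\longrightarrow eR(\cS)e,\qquad \psi(F(m))=\lambda\alpha^mh_F\rho .$$
\end{theorem}

\begin{proof}
Write $\widehat F(m)=\lambda\alpha^mh_F\rho$. By Block 2, for each colour $\kappa=(F,p,q)$ we have
\begin{equation}\label{eq:paths}
\lambda\alpha^mh_\kappa\beta^n\rho=\widehat F(m+pn+q)\qquad(m,n\in\Z^+).
\end{equation}
Multiply the relations in Block 3 of kinds (R1) and (R2) on the right by $\beta^m\rho$, and those of kind (R3) on the left by $\lambda\alpha^m$. By \eqref{eq:paths}, the sequences $\widehat F$ satisfy the corresponding rules. They obviously satisfy the rules of kinds (R4) and (R5). Hence $\psi$ is well defined. A closed path at $v_0$ is a product of generators of $A$ and of paths as in \eqref{eq:paths}, so $\psi$ is surjective.

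To prove injectivity, take $C=C(\cS)$ above. For $\kappa=(F,p,q)$ define the $C$-linear map $h_\kappa\colon P_2\to P_1$ by
$$(h_\kappa\delta_n)(m)=F(m+pn+q).$$
Block 1 is clearly satisfied. The $m$-th entries of $h_\kappa\beta\delta_n$ and $\alpha^ph_\kappa\delta_n$ both equal $F(m+pn+p+q)$, and those of $h_\kappa\delta_0$ and $\alpha^qh_F\delta_0$ both equal $F(m+q)$. This gives Block 2. Finally,
$$\lambda h_\kappa\delta_n=F(pn+q),\qquad (h_F\rho c)(m)=F(m)c\quad(c\in P_0),$$
so each relation in Block 3 follows from the corresponding rule in $C$. Thus $R(\cS)$ acts on $P$. The element $\psi(c)$ acts on $P_0=C$ as left multiplication by $c$, since this is true for the generators of $C$. Therefore $\psi$ is injective.
\end{proof}

From now on we identify $C(\cS)$ with $eR(\cS)e$.

\subsection{The growth of $R(\cS)$}

\begin{proposition}\label{prop:growth}
Put $R=R(\cS)$ and $C=C(\cS)$, and assume that $C\neq0$. Let $U_n\subseteq C$ be the span of $1$, the generators of $A$, and all $F(m)$ with $m\le n$.
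\begin{enumerate}
\item There is a positive integer $\gamma$ such that $\dim R_n\le\gamma n^2\dim (U_{\gamma n})^n$ for all $n\ge1$.
\item If $C$ is finitely generated, then $\GK R\ge\GK C+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose a positive integer $\gamma_0$ with $\gamma_0\ge p+q$ for all colours $(F,p,q)$. In a path of length at most $n$, replace each $h_\kappa\beta^j$ by $\alpha^{pj}h_\kappa$. A path which avoids $v_0$ becomes $\alpha^i$, $\beta^i$ or $\alpha^ih_\kappa$, with $i\le\gamma_0n$. Any other path, cut at its first and last visits to $v_0$, takes the form $wcw'$ with
\begin{equation}\label{eq:ends}
w\in\{e,\ \beta^i\rho,\ \alpha^ih_\kappa\rho\},\qquad w'\in\{e,\ \lambda\alpha^j,\ \lambda\alpha^jh_{\kappa'}\},
\end{equation}
where $i,j\le\gamma_0n$. By \eqref{eq:paths} we have $c\in(U_{\gamma_0n})^n$. There are $O(n)$ choices for each of $w$ and $w'$, which gives the estimate.

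(2) Let $V$ be a finite-dimensional generating subspace of $C$ containing its unit, and choose $k$ with $V\subseteq R_k$. For $c_{ij}\in C$, the element $\sum_{i,j}\beta^i\rho c_{ij}\lambda\alpha^j$ sends $\eta\in P_1$ to $\sum_{i,j}\delta_ic_{ij}\eta(j)$. So it vanishes only if all the $c_{ij}$ vanish. Taking $0\le i,j\le n$ and $c_{ij}\in V^n$, we obtain $\dim R_{(k+2)n+2}\ge(n+1)^2\dim V^n$.
\end{proof}

\section{Simulating register machines}\label{sect:machines}

Throughout this section, $K$ is a finitely generated field and $A$ is a finitely presented $K$-algebra. Let $\cU\subseteq A$ be the finite set consisting of $1$, the generators of $A$, and a finite set of field generators of $K$.

\begin{definition}\label{def:effective}
An \emph{effective enumeration} of an $A$-ring $C$ is a surjection $i\mapsto c_i$ from $\Z^+$ onto $C$, with $c_0=1$, such that the sets
$$\{(i,j,k):c_i+c_j=c_k\},\qquad\{(i,j):uc_i=c_j\},\qquad\{(i,j):c_iu=c_j\}$$
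are recursively enumerable for all $u\in\cU$. We denote by $V_\ell$ the $K$-linear span of $c_0,\dots,c_\ell$ and the image of $\cU$.
\end{definition}

The goal of the section is the following result.

\begin{theorem}\label{thm:epic}
Let $C$ be a nonzero epic $A$-ring with an effective enumeration. Then there is a system $\cS$ over $A$ such that $eR(\cS)e\cong C$ as $A$-rings. Moreover, there is a positive integer $\gamma$ such that, for all $n\geq 1$,
\begin{equation}\label{eq:bound}
\dim R(\cS)_n\le\gamma n^2\dim(V_{\ell(n)})^{2n},\qquad\text{where }\ell(n)=\lceil\log_2(\gamma n+1)\rceil .
\end{equation}
\end{theorem}

We first work with unknowns depending on several indices, and then pack these indices into one.

\subsection{Arrays}
An \emph{array} of dimension $d$ in an $A$-ring $T$ is a map $(\Z^+)^d\to T$. For $\omega\in(\Z^+)^d$, let $|\omega|$ be the sum of its coordinates. An \emph{array rule} is a condition on unknown arrays, all of the same dimension, of one of the following kinds:
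\begin{enumerate}[\rm({A}1)]
\item $F(\omega+\mu)=G(\omega+\nu)$ for all $\omega$ whose coordinates indexed by $Z$ vanish, where $\mu,\nu\in(\Z^+)^d$ and $Z\subseteq\{1,\dots,d\}$ are fixed;
\item one of the pointwise identities $G=uF$, $G=Fu$, $H=F+G$ or $F=u$, where $u\in A$.
\end{enumerate}
Since (A2) provides constant arrays, we may put $0$ or $1$ on one side of (A1).

\begin{lemma}\label{lem:arrays}
Let $C$ be an $A$-ring with an effective enumeration. There is a finite set of array rules whose solutions in any $A$-ring $T$ correspond bijectively, and naturally in $T$, to the $A$-bimodule maps $\varphi\colon C\to T$ with $\varphi(1)=1$. In the solution corresponding to the identity of $C$, every array satisfies $F(\omega)\in(V_{|\omega|})^2$ for all $\omega$.
\end{lemma}

\begin{proof}
For a sequence $\xi=(\xi_i)$ in an $A$-ring and $a\in(\Z^+)^3$, consider the finitely many expressions
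\begin{equation}\label{eq:relators}
\xi_{a_1}+\xi_{a_2}-\xi_{a_3},\qquad u\xi_{a_1}-\xi_{a_2},\qquad\xi_{a_1}u-\xi_{a_2}\qquad(u\in\cU).
\end{equation}
For each of them, say $w(\xi,a)$, let $S_w$ be the set of those $a$ for which it vanishes when $\xi_i=c_i$ for all $i$. This set is recursively enumerable. Choose a register machine for it, as in Subsection \ref{subsect:machines}. Adding idle registers, we may assume that all these machines have the same number $s$ of registers.

We take $d=s+7$ and write
$$\omega=(a,z,y,t)\in(\Z^+)^3\times(\Z^+)^3\times(\Z^+)^s\times\Z^+ .$$
The corresponding unit vectors are denoted by $\mathbf a_k$, $\mathbf z_k$, $\mathbf y_j$ and $\mathbf t$.

\smallskip
\emph{Step 1: an unknown sequence.} Introduce arrays $X,X_1,X_2,X_3$ with the following rules, for $k=1,2,3$:
\begin{align*}
X_k(\omega+\mathbf e)&=X_k(\omega)&&\text{for each unit vector }\mathbf e\ne\mathbf a_k,\\
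X(\omega+\mathbf a_k)&=X(\omega+\mathbf a_1),\\
X(\omega)&=X_k(\omega)&&\text{if $a_j=0$ for both indices $j\ne k$},\\
X(\omega)&=1&&\text{if }a=0 .
\end{align*}
The first line says that $X_k$ depends only on $a_k$. The second says that $X$ depends on $a$ only through $a_1+a_2+a_3$. So the solutions are given by $X_k(\omega)=\xi_{a_k}$ and $X(\omega)=\xi_{a_1+a_2+a_3}$, where $\xi$ is an arbitrary sequence in $T$ with $\xi_0=1$.

With finitely many rules (A2) we now define, for each expression $w$ in \eqref{eq:relators}, an array $W$ such that $W(\omega)=w(\xi,a)$.

\smallskip
\emph{Step 2: running the machines.} Fix $w$, and introduce an array $E_\sigma$ for each state $\sigma$ of its machine. Impose $E_{\sigma_\infty}=W$. For $\sigma\ne\sigma_\infty$, impose $E_\sigma(\omega)=0$ if $t=0$. If the instruction at $\sigma$ is (M1), impose also
$$E_\sigma(\omega+\mathbf t)=E_{\sigma'}(\omega+\mathbf y_j).$$
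If it is (M2), impose instead
$$E_\sigma(\omega+\mathbf t)=E_{\sigma'}(\omega)\ \text{ if }y_j=0,\qquad E_\sigma(\omega+\mathbf t+\mathbf y_j)=E_{\sigma''}(\omega).$$
Induction on $t$ shows that, for each $\xi$, these rules have exactly one solution. Namely, $E_\sigma(\omega)=w(\xi,a)$ if the machine started in state $\sigma$ with contents $y$ halts in at most $t$ steps, and $E_\sigma(\omega)=0$ otherwise.

\smallskip
\emph{Step 3: supplying the input.} For the same $w$, introduce an array $D$ with the rules
$$D(\omega+\mathbf z_k)=D(\omega+\mathbf a_k+\mathbf y_k)\quad(k=1,2,3),\qquad D(\omega)=E_{\sigma_0}(\omega)\ \text{ if }z=0 .$$
By induction on $|z|$, these rules again have exactly one solution:
$$D(a,z,y,t)=E_{\sigma_0}\big(a+z,\,0,\,y+(z,0,\dots,0),\,t\big).$$
Our last rule is that $D(\omega)=0$ if $a=0$ and $y=0$. Now $D(0,z,0,t)$ equals $w(\xi,z)$ if the machine halts on the input $z$ within $t$ steps, and it equals $0$ otherwise. So this rule says precisely that $w(\xi,z)=0$ for all $z\in S_w$.

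\smallskip
\emph{Step 4: the solutions.} Carry out Steps 2 and 3 for every $w$. The solutions of all the rules then correspond to the sequences $\xi$ with $\xi_0=1$ and $w(\xi,a)=0$ for all $w$ and all $a\in S_w$.

Let $\xi$ be such a sequence. Taking $u=1$ in \eqref{eq:relators}, we see that $c_i=c_j$ implies $\xi_i=\xi_j$. So $\varphi(c_i)=\xi_i$ defines a map $C\to T$. It is additive, it sends $1$ to $1$, and it commutes with left and right multiplication by $\cU$. The elements of $A$ with this last property form a subring, which contains the inverse of any of its elements that is invertible in $A$. This subring therefore contains $K$, and hence it is $A$. Thus $\varphi$ is a bimodule map. Conversely, each bimodule map with $\varphi(1)=1$ gives such a sequence $\xi_i=\varphi(c_i)$.

Finally, the formulas above show that the entry at $\omega$ of any of our arrays is a linear combination of elements $u\xi_i$ and $\xi_iu$, with $u\in\cU$ and $i\le|\omega|$. This proves the last assertion.
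\end{proof}

\subsection{From arrays to sequences}

\begin{proof}[Proof of Theorem \ref{thm:epic}]
Take the rules of Lemma \ref{lem:arrays}, and let $d$ be their dimension. Let $\pi_1,\dots,\pi_d$ be distinct primes, and write $\pi^\omega=\prod_j\pi_j^{\omega_j}$. Let $\Lambda$ be the set of positive integers divisible by none of the $\pi_j$. Every positive integer is uniquely of the form $k\pi^\omega$ with $k\in\Lambda$. Hence a sequence $F$ is the same thing as a family of arrays
$$F^{(k)}(\omega)=F(k\pi^\omega-1)\qquad(k\in\Lambda).$$
We define a system $\cS$ with one symbol for each unknown array. Its rules will say that, for every $k\in\Lambda$, the arrays $F^{(k)}$ satisfy the array rules.

For a rule (A1), put $M=\prod_{j\in Z}\pi_j$. The required condition is that $F(\pi^\mu n-1)=G(\pi^\nu n-1)$ for all $n\ge1$ coprime to $M$. Writing $n=Mm+r$, we express it by the finitely many rules
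$$F\big(\pi^\mu Mm+(\pi^\mu r-1)\big)=G\big(\pi^\nu Mm+(\pi^\nu r-1)\big)$$
of kind (R1), where $1\le r\le M$ and $\gcd(r,M)=1$. The first three identities in (A2) become rules (R2), (R3) and (R4). The identity $F=u$ becomes the two rules $F(m+1)=F(m)$ and $F(0)=u$.

By Lemma \ref{lem:arrays}, a solution of $\cS$ in an $A$-ring $T$ is a family $(\varphi_k)_{k\in\Lambda}$ of bimodule maps $C\to T$ sending $1$ to $1$. By Lemma \ref{lem:epic}, all the $\varphi_k$ are equal to one homomorphism of $A$-rings. Conversely, every such homomorphism gives a solution. So $C(\cS)$ and $C$ represent the same functor on $A$-rings, and Theorem \ref{thm:corner} gives $eR(\cS)e\cong C(\cS)\cong C$.

Under this isomorphism, the generators $F(m)$ form the solution corresponding to the identity of $C$. If $m+1=k\pi^\omega$, then $|\omega|\le\log_2(m+1)$. In the notation of Proposition \ref{prop:growth}, the last assertion of Lemma \ref{lem:arrays} therefore gives $U_{\gamma n}\subseteq(V_{\ell(n)})^2$. Now \eqref{eq:bound} follows from Proposition \ref{prop:growth}(1).
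\end{proof}

\section{Corners of finitely presented algebras}\label{sect:corners}

In this section $K$ is a finitely generated field. The next lemma is a simple form of the affinization construction (see \cite{Beidar,Bell}), in which we keep track of the relations.

\begin{lemma}\label{lem:affinization}
Every recursively presented $K$-algebra $C$ is isomorphic to a corner of a finitely generated, recursively presented $K$-algebra.
\end{lemma}

\begin{proof}
Fix a recursive presentation of $C$ on generators $x_0,x_1,\dots$. Let $B$ be generated by orthogonal idempotents $v_0,v_1$ with sum $1$ and by elements $\lambda=v_0\lambda v_1$, $\alpha=v_1\alpha v_1$ and $g=v_1gv_0$. Impose the relations of $C$, with $\lambda\alpha^ig$ in place of $x_i$ and $v_0$ in place of $1$. Then $B$ is finitely generated and recursively presented, and $x_i\mapsto\lambda\alpha^ig$ defines a surjection $C\to v_0Bv_0$.

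The algebra $B$ acts on $P_0\oplus P_1$ by the formulas \eqref{eq:rep} for $\lambda$ and $\alpha$, together with $(gc)(m)=x_mc$. Indeed, $\lambda\alpha^ig$ then acts on $P_0=C$ as left multiplication by $x_i$, so the relations hold. This also shows that the surjection is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $R$ be finitely presented and let $e\in R$ be an idempotent. The algebra $eRe$ is generated by the elements $ewe$, where $w$ runs over the words in the generators of $R$. The set of all relations among these elements is recursively enumerable, because so is the defining ideal of $R$. Hence $eRe$ is recursively presented.

For the converse, note that a corner of a corner is a corner. By Lemma \ref{lem:affinization} we may assume that $C$ is finitely generated, and we may also assume that $C\ne0$. Let $A$ be a free algebra of finite rank mapping onto $C$, so that $C$ is an epic $A$-ring. List the elements of $A$ in a computable way, starting with $1$, and insert repetitions of $1$ so that the $i$-th element has degree at most $i$. Since $C$ is recursively presented, their images $c_i$ form an effective enumeration. Theorem \ref{thm:epic} gives a finitely presented algebra $R=R(\cS)$ with $eRe\cong C$.

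Let $V\subseteq C$ be the span of $1$ and the images of the generators of $A$. Then $V_\ell\subseteq V^\ell$ for $\ell\ge1$, so \eqref{eq:bound} gives $\dim R_n\le\gamma n^2\dim V^{2n\ell(n)}$. Since $\ell(n)=O(\log n)$, we get $\GK R\le\GK C+2$. The reverse inequality is Proposition \ref{prop:growth}(2).
\end{proof}

As a first application, the radical of a finitely presented algebra can be very far from nil.

\begin{corollary}\label{cor:free}
There is a finitely presented $K$-algebra whose Jacobson radical contains two elements generating a free subalgebra of rank two.
\end{corollary}

\begin{proof}
Let $C_0=K\langle x,y\rangle$, with the augmentation $\varepsilon\colon C_0\to K$ which kills $x$ and $y$. Obtain $C_{n+1}$ from $C_n$ by adjoining a two-sided inverse for each polynomial in the generators of $C_n$ on which $\varepsilon$ is nonzero. At each stage $\varepsilon$ extends uniquely, and its values are computable uniformly in $n$. So $C=\varinjlim C_n$ is recursively presented. Every element outside $\ker\varepsilon$ is invertible in $C$, whence $J(C)=\ker\varepsilon$. The inclusion of $C_0$ in the power series algebra $K\langle\!\langle x,y\rangle\!\rangle$ extends to $C$, so $x,y\in J(C)$ generate a free subalgebra. Now apply Theorem \ref{ThmA} and \eqref{eq:radical}.
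\end{proof}

\section{The Jacobson radical}\label{sect:radical}

\subsection{A prime quotient}
Let $K$ be any field and let $\cS$ be a system. Put $R=R(\cS)$ and $C=eRe$, and consider the ideal
$$N=\{r\in R: eRrRe=0\}.$$

\begin{proposition}\label{prop:prime}
Assume that $C$ is a commutative principal ideal domain. Then:
\begin{enumerate}
\item $\ol R=R/N$ is prime, and $e\ol Re\cong C$.
\item The $C$-modules $Re/Ne$ and $eR/eN$ are torsion-free.
\item Let $a_1,\dots,a_k\in Re$ be $C$-linearly independent modulo $Ne$, and let $b_1,\dots,b_k\in eR$. If $\sum a_ib_i\in N$, then all the $b_i$ belong to $eN$.
\item $\ol R$ is finitely presented.
\end{enumerate}
\end{proposition}

\begin{proof}
Observe that $Ne=\{a\in Re:eRa=0\}$ and $eN=\{b\in eR:bRe=0\}$.

(1) Clearly $eNe=0$. If $r,r'\notin N$, choose nonzero elements $c\in eRrRe$ and $c'\in eRr'Re$. Since $cc'\ne0$, we have $rRr'\not\subseteq N$.

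(2) Let $a\in Re$ and $0\ne c\in C$, with $ac\in Ne$. Then $(eRa)c=0$ in the domain $C$, so $a\in Ne$. The other side is symmetric.

(3) For every $a\in Re$ we have $\sum a_i(b_ia)\in Ne$, with $b_ia\in C$. By independence, $b_ia=0$ for all $i$. Thus $b_i\in eN$.

(4) We have to show that $N$ is a finitely generated ideal. Put $\theta=\alpha+\beta$. We make $Re$ a module over the polynomial ring $C[\Theta]$, letting $C$ act on the right and $\Theta$ act as left multiplication by $\theta$. By \eqref{eq:ends}, this module is generated by $e$, $\rho$ and the elements $h_\kappa\rho$. In the same way $eR$ is a $C[\Theta]$-module, with $C$ acting on the left and $\theta$ on the right. For a colour $\kappa=(F,p,q)$ we have $\lambda\alpha^jh_\kappa\theta=\lambda\alpha^{j+p}h_\kappa$, with $p\ge1$. So $eR$ is generated by $e$, $\lambda$ and the finitely many elements $\lambda\alpha^jh_\kappa$ with $j<p$.

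Since $C[\Theta]$ is noetherian, the submodules $Ne$ and $eN$ are finitely generated. Hence the ideal $N_0\subseteq N\cap ReR$ which they generate is a finitely generated ideal of $R$.

We claim that $N\cap ReR=N_0$. Let $r=\sum a_ib_i\in N$, with $a_i\in Re$ and $b_i\in eR$. By (2), the images of the $a_i$ generate a free submodule of $Re/Ne$. Expressing them in terms of a basis, and changing $r$ by an element of $N_0$, we may assume that the $a_i$ are independent modulo $Ne$. Then $r\in N_0$ by (3). This proves the claim.

It follows that $N/N_0$ embeds in $R/ReR$ as an $R$-bimodule. The algebra $R/ReR$ is generated by $v_1$, $v_2$ and the $h_\kappa$ as a left module over $K[\theta]$, so it is left noetherian. Hence $N/N_0$ is a finitely generated left $R$-module, and $N$ is a finitely generated ideal.
\end{proof}

\subsection{The dependence on the field}

\begin{proof}[Proof of Theorem \ref{ThmB}]
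(iii)$\Rightarrow$(ii). The element $x$ lies in the radical of $K[x]_{(x)}$ and is not nilpotent. Apply \eqref{eq:radical}.

\smallskip
(ii)$\Rightarrow$(i). We use Amitsur's argument for transcendental extensions \cite{Am57}. Suppose that $K$ has infinite transcendence degree, that $R$ is finitely presented, and that $r\in J(R)$. There are a finitely generated subfield $K_0$ and a $K_0$-algebra $B$ such that $R=B\otimes_{K_0}K$ and $r\in B$. Choose $\tau\in K$ transcendental over $K_0$.

The element $1-\tau r$ is invertible in $R$. Applying a $K_0(\tau)$-linear retraction $K\to K_0(\tau)$, we see that it is invertible in $B\otimes_{K_0}K_0(\tau)$. So $(1-\tau r)w=f$ for some $w\in B[\tau]$ and some nonzero $f=\sum f_i\tau^i\in K_0[\tau]$. In $B[[\tau]]$ this reads $w=f\sum_n r^n\tau^n$, whence $\sum_if_ir^{n-i}=0$ for large $n$. The left-hand side is a power of $r$ times the sum of a nonzero scalar and an element of $J(R)$. That sum is a unit, so $r$ is nilpotent. Thus (ii) fails.

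\smallskip
(i)$\Rightarrow$(iii). Choose a finitely generated subfield $K_0$ over which $K$ is algebraic. Let $A=K_0[x]$ and $C_0=K_0[x]_{(x)}$, an epic $A$-ring. List in a computable way all fractions $c_i=f_i/g_i$ with $f_i,g_i\in K_0[x]$ and $g_i(0)\ne0$. We start with $1/1$, and we repeat this fraction as needed to ensure that $\deg f_i\le i$ and $\deg g_i\le i$. This is an effective enumeration of $C_0$. Let $\cS$ be the system given by Theorem \ref{thm:epic}.

For $\ell\ge1$, the space $g_0\cdots g_\ell V_\ell$ consists of polynomials of degree at most $\ell^2+\ell$. Hence $\dim(V_\ell)^{2n}\le2n(\ell^2+\ell)+1$, and \eqref{eq:bound} gives
$$\dim R(\cS)_n=O(n^3\log^2n).$$
Let $R=R(\cS)\otimes_{K_0}K$. This is the algebra of the same system regarded over $K[x]$, and $\GK R\le3$. Every polynomial in $K[x]$ with nonzero constant term divides a polynomial in $K_0[x]$ with nonzero constant term, because its roots are nonzero and algebraic over $K_0$. Therefore
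$$C:=eRe\cong C_0\otimes_{K_0}K=K[x]_{(x)}.$$
By Proposition \ref{prop:prime}, $\ol R=R/N$ is a finitely presented prime algebra with corner $C$. It remains to prove that $\GK\ol R\ge3$.

Put $L=K(x)$. The algebra $\ol R$ acts by $L$-linear maps on $Q=\ol Re\otimes_CL$. We claim that $Q$ has infinite dimension over $L$. Otherwise, the matrix entries of the generators of $\ol R$ would generate a finitely generated $K$-subalgebra of $L$ containing the traces of all elements of $\ol R$. An element $c\in C$ maps $Q$ into the line $eQ$ and acts on this line as the scalar $c$, so its trace is $c$. Thus $C$ would lie in a finitely generated subalgebra of $K(x)$. This is impossible, since infinitely many monic irreducible polynomials are invertible in $C$. The claim follows.

The subspaces $(\ol R_ne)L$ have union $Q$, and their chain becomes constant as soon as two consecutive terms agree. So the chain is strictly increasing, and $\ol R_ne$ contains $C$-linearly independent elements $a_0,\dots,a_n$. By the symmetric argument, $e\ol R_n$ contains $C$-linearly independent elements $b_0,\dots,b_n$. If $\sum_{i,j}a_ic_{ij}b_j=0$ with $c_{ij}\in C$, then Proposition \ref{prop:prime}(3) gives $\sum_jc_{ij}b_j=0$ for each $i$, and so all the $c_{ij}$ vanish. Hence the elements
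$$a_ix^kb_j\in\ol R_{3n}\qquad(0\le i,j,k\le n)$$
are linearly independent over $K$. We conclude that $\GK\ol R=3$.
\end{proof}

\subsection{An explicit presentation}
Over a finite field, $K[x]_{(x)}$ is obtained from $K[x]$ by inverting only the polynomials $1-x^m$. If we allow a second loop at $v_1$, three connectors suffice to do this, and no machine is needed.

\begin{example}\label{ex:explicit}
Let $K$ be algebraic over a finite field. Let $R$ be generated by orthogonal idempotents $v_0,v_1,v_2$ with sum $1$, and by elements
\begin{gather*}
x\in v_0Rv_0,\qquad\lambda\in v_0Rv_1,\qquad\alpha,x'\in v_1Rv_1,\\
h_1,h_2,h_3\in v_1Rv_2,\qquad\beta\in v_2Rv_2,\qquad\rho\in v_2Rv_0,
\end{gather*}
subject to the further relations
\begin{gather*}
x\lambda=\lambda x',\qquad x'\alpha=\alpha x',\qquad x'h_1\rho=h_1\rho x,\\
h_1\beta=\alpha h_1,\qquad h_2\beta=x'\alpha h_2,\qquad h_3\beta=h_3=\alpha h_3,\\
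h_2\rho=h_1\rho,\qquad\lambda h_3\rho=v_0,\qquad\lambda h_1-x\lambda h_2=\lambda h_3 .
\end{gather*}
We claim that $v_0Rv_0\cong K[x]_{(x)}$. By \eqref{eq:radical}, $x$ is then a non-nilpotent element of $J(R)$.

Put $Y_m=\lambda\alpha^mh_1\rho$. By the first row of relations, $Y_m$ commutes with $x$. The path $\lambda(x')^i\alpha^jh_k\beta^n\rho$ equals $x^iY_{j+n}$, $x^{i+n}Y_{j+n}$ or $x^i$, according as $k=1$, $2$ or $3$. So $v_0Rv_0$ is generated by $x$ and the $Y_m$. Multiplying the last relation on the right by $\beta^m\rho$ gives $(v_0-x^{m+1})Y_m=v_0$. Thus $v_0Rv_0$ is a quotient of
$$C=K[x]\big[(1-x^{m+1})^{-1}:m\in\Z^+\big].$$

Now write $y_m=(1-x^{m+1})^{-1}\in C$, and use the module $P$ of Subsection \ref{subsect:rep}. Let $x'$ act on $P_1$ as multiplication by $x$, and set
$$(h_1\delta_n)(m)=y_{m+n},\qquad(h_2\delta_n)(m)=x^ny_{m+n},\qquad(h_3\delta_n)(m)=1 .$$
The last relation holds because $y_n-x^{n+1}y_n=1$, and the others are immediate from \eqref{eq:rep}. The image of $c\in C$ acts on $P_0=C$ as multiplication by $c$, so $v_0Rv_0\cong C$.

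Finally, let $f\in K[x]$ satisfy $f(0)\ne0$, and let $K_1$ be a finite subfield containing its coefficients. Then $x$ is a unit in the finite ring $K_1[x]/(f)$, so $f$ divides $1-x^m$ for some $m\ge1$. Hence $C=K[x]_{(x)}$, as claimed.
\end{example}

\end{document}
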